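# Boundaries with summable mean curvature: bubbling and the Gibbs–Thomson law in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sequences of boundaries are studied whose mean curvature approaches a constant, or an ambient Sobolev function, merely in $L^1$. The limit is shown to satisfy the same curvature equation although sheets may collapse. Consequently, sets of bounded perimeter whose mean curvature is almost constant in $L^1$ are close to a union of equal balls. The exponent one is optimal and no pointwise curvature bound is assumed. Moreover, two results known up to dimension three are proven in all higher dimensions: flat volume preserving mean curvature flows approach a union of equal balls, and the Mullins–Sekerka problem has global weak solutions obeying the Gibbs–Thomson law.

**Contents.** Introduction · 1 Notation · 2 Some preliminaries · 3 A bound for the first variation · 4 A decay estimate for the tilt · 5 An inequality for the uppermost sheet · 6 The compactness theorem · 7 Almost constant mean curvature · 8 Two geometric flows · References

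## Introduction

**Overview.** The energy inequality of a geometric flow typically controls the mean curvature in a Lebesgue space whose exponent does not grow with the dimension. If the exponent is below the dimension of the hypersurface, thin tentacles and clouds of tiny components may occur. Density estimates then fail, and so do the usual arguments by maximum principle. For this reason several basic results have been confined to $\mathbf R^2$ and $\mathbf R^3$.

Menne showed in [Men12] that the tilt of an integral varifold decays at almost every point even in this range of exponents. His idea is that the isoperimetric inequality makes the ill-behaved part of the varifold superlinearly small, while a coercive estimate with a truncated test field turns control of the height into control of the tilt. Here this idea is applied to the limit of a sequence of boundaries. Together with an inequality for the uppermost sheet of the approximating boundaries, it replaces the maximum principle.

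**Known results.** Throughout, $m\ge2$ and $n=m+1$. The *admissible* sets defined in 1.1 include all open sets of class $2$ and the minimisers in the usual time discrete schemes.

*Hypotheses.* Suppose $U\subset\mathbf R^n$ is open, $E_j$ are admissible in $U$ with boundaries $\Sigma_j$, associated varifolds $V_{E_j}$ and mean curvatures $H_j$, the functions $w_j:U\to\mathbf R$ are continuous, and, for every compact $K\subset U$,

$$
\begin{gathered}
\chi_{E_j}\to\chi_E\ \text{in }L^1_{\rm loc},\qquad V_{E_j}\to V,\qquad w_j\to w\ \text{weakly in }W^{1,1}_{\rm loc},\\
\int_{K\cap\Sigma_j}|H_j-w_j|\,d\mathscr H^m\to0,\qquad \sup_j\int_{K\cap\Sigma_j}|H_j|\,d\mathscr H^m<\infty .
\end{gathered}\tag{H}
$$

The question is whether $\partial^*E$ has mean curvature $w$. Passing to the limit in the first variation only gives $w$ divided by the multiplicity of $V$. Schätzle [Sch01] gave a positive answer if $H_j=w_j$ and the $w_j$ are bounded in $W^{1,p}$ with $p>n/2$. This covers the energy space $W^{1,2}$ only for $n\le3$.

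Röger [Rög05] deduced the existence of weak solutions of the Mullins–Sekerka problem in three dimensions; see also Hensel and Stinson [HS24] for $n\le 3$. In higher dimensions, the theorem of Luckhaus and Sturzenhecker [LS95] is conditional on the convergence of perimeters. The varifold solutions of Chen [Che96] exist in all dimensions, but integrality and the curvature equation for the phase boundary are not part of that notion.

For constant $w$ one asks whether almost constant mean curvature forces a set to be near a union of equal balls. This is known in the following cases.

- The deviation is small in $L^\infty$, by Ciraolo and Maggi [CM17].
- It is small in $L^2$ and the mean curvature has a positive lower bound, by Delgadino, Maggi, Mihaila and Neumayer [DMMN18].
- It is small in the sense of distributions and the perimeters converge, by Delgadino and Maggi [DM19].
- It is small in $L^m$, by Julin and Niinikoski [JN23].
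- It is small in $L^1$, by Poggesi [Pog24], with constants depending on a gradient bound for the torsion function. Such a bound is available under a pointwise lower bound for the mean curvature.

The volume preserving mean curvature flow supplies smallness in $L^2$ and no pointwise bound. Accordingly, the long time behaviour of general flat flows was determined for $n\le3$ only, see [JN23, JMPS23, JMOS25]. For a fixed time step it is known in all dimensions, see [MPS22]. The questions for $n\geq 4$ appear to have remained open.

**Results of the present paper.** The bubbling theorem holds with the weakest possible exponent.

**7.2 Theorem.** *Suppose $E_j$ are admissible in $\mathbf R^n$, their volumes tend to a positive, finite number, their perimeters are bounded, and $\int_{\Sigma_j}|H_j-\lambda_j|\,d\mathscr H^m\to0$ for some $\lambda_j\in\mathbf R$.*

*Then, along a subsequence, $E_j$ is asymptotic in measure and in perimeter to a union of finitely many disjoint balls of equal radius.*

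It is derived from the answer to the question above.

**6.1 Theorem.** *Suppose (H) holds. Then $V$ is integral and $\partial^*E$ has mean curvature $w$. Moreover, $\|V\|$ almost everywhere, $w\ge0$ where $E$ has density zero and $w\le0$ where $E$ has density one.*

If $H_j=w_j$ and the $w_j$ are bounded in $W^{1,p}$ with $p\ge2n/(n+2)$, then the last condition in (H) is automatic, see 6.2. This threshold is sharp and is always less than $2$. Two consequences follow for every $n\ge3$.

**8.2 Theorem.** *For every flat volume preserving mean curvature flow in $\mathbf R^n$ there is $k$ such that the distance in measure from the evolving set to the unions of $k$ disjoint equal balls tends to zero as $t\to\infty$.*

**8.3 Theorem.** *The Mullins–Sekerka problem on the flat $n$ torus has a global weak solution obeying the Gibbs–Thomson law for every nontrivial initial set of finite perimeter.*

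These results are qualitative. No rate is obtained, and the balls in 8.2 are not shown to come to rest. Also, within its range of exponents, [Sch01] allows arbitrary sets of finite perimeter, whereas the approximating sets here are admissible.

**Overview of proof.** As in [Sch01], the uppermost sheet of $\Sigma_j$ is a subsolution of the prescribed mean curvature equation. Here this fact is used in divergence form, see 5.1. The right hand side then enters only through its $L^1$ norm. Since the flux is bounded by one, cutting off a tentacle costs no more than its cross section.

The inequality is tested in a cylinder of radius $r$ about a typical point of $V$. The main terms have order $r^m$. To make the errors negligible, both the integral of the tilt and the mass far from the tangent plane must be $o(r^{m+1})$. The optimal decay rates for the quadratic tilt-excess in [Men12, 10.6, 10.7] are too slow to give this. However, the method behind them does give it if the tilt is measured in $L^1$ and relative to a curved comparison surface, see 4.1. Such surfaces are provided by [Men13].

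For constant $w$, the sign condition in 6.1 excludes collapsed sheets inside $E$. The Heintze–Karcher inequality then excludes those outside.

## 1 Notation

**General.** Open and closed balls are denoted by $\mathbf U(a,r)$ and $\mathbf B(a,r)$, and $|A|=\mathscr L^n(A)$ for $A\subset\mathbf R^n$. Vectors in $\mathbf R^n=\mathbf R^m\times\mathbf R$ are written $z=(z',z_n)$. The letter $\Gamma$ denotes positive, finite numbers which may change from line to line.

**Varifolds.** The symbols $\mathbf{IV}_m(U)$, $\|V\|$, $\delta V$, $\|\delta V\|$ and $\Theta^m$ are those of Allard [All72]. A plane $S$ is identified with the orthogonal projection onto it. The mean curvature vectors of a varifold $V$ and of a hypersurface $M$ are $\mathbf h(V;\cdot)$ and $\mathbf h(M;\cdot)$.

**Sets of finite perimeter.** The perimeter, reduced boundary and exterior normal of $E$ are $P(E)$, $\partial^*E$ and $\nu_E$. The unit density varifold of $\partial^*E$ is $V_E$. The sets of points where $E$ has density zero and one are $E^0$ and $E^1$. Recall that $\mathscr H^m$ almost every point lies in $E^0\cup E^1\cup\partial^*E$.

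**Sobolev functions.** Precise representatives are used. If $w\in W^{1,1}_{\rm loc}$ and $\gamma\in L^1_{\rm loc}$, then $\mathscr H^m$ almost every $a$ satisfies

$$
\int_{\mathbf B(a,r)}\big(r^{-1}|w-w(a)|+|\gamma|\big)\,d\mathscr L^n=o(r^m)\quad\text{as }r\to0+, \tag{1}
$$

see [EG92].

**1.1 Definition.** An open subset $E$ of $U$ is *admissible in $U$* if $\Sigma=U\cap\partial E$ has locally finite $\mathscr H^m$ measure and there are a relatively closed set $Z\subset\Sigma$ and a continuous function $H:\Sigma\to\mathbf R$ with the following three properties.

1. $\mathscr H^m(Z)=0$, the set $\Sigma\setminus Z$ is dense in $\Sigma$, and $E$ is a domain of class $2$ near each point of $\Sigma\setminus Z$.
2. No point of $Z$ lies on the boundary of an open ball contained in $U\setminus\Sigma$.
3. $\delta V_E(X)=\int_\Sigma H\,X\cdot\nu_E\,d\mathscr H^m$ for $X\in C^1_c(U,\mathbf R^n)$.

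**1.2 Remark.** The function $H$ is positive for balls. If $E$ is admissible, so is $U\setminus\overline E$, with $H$ replaced by $-H$.

A $(\Lambda,r_0)$ perimeter minimiser whose mean curvature is given by a Hölder continuous function has an admissible representative. Indeed, the first property follows from [Mag12, Part III] and Schauder theory. The second holds because a minimising cone contained in a half space is a hyperplane.

**1.3 Definition.** One says that $\partial^*E$ *has mean curvature* $w$ if countably many hypersurfaces of class $2$ cover $\mathscr H^m$ almost all of $\partial^*E$ and every hypersurface $M$ of class $2$ satisfies

$$
\mathbf h(M;z)=-w(z)\,\nu_E(z)\quad\text{for $\mathscr H^m$ almost all }z\in M\cap\partial^*E .
$$

This determines $w$ almost everywhere on $\partial^*E$.

## 2 Some preliminaries

This section records the theorems on varifolds and sets which are used without proof.

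**2.1 Theorem** (Allard [All72, 5.1, 6.4, 7.3, §8]).

1. *A limit of integral varifolds with locally bounded mass and first variation is integral, and its first variation is a Radon measure.*
2. *If $V\in\mathbf{IV}_m(U)$, $\|\delta V\|$ is a Radon measure and $0\le f\in C_c^1(U)$, then*
$$\Big(\int f^{m/(m-1)}d\|V\|\Big)^{1-1/m}\le\Gamma\Big(\int|S\nabla f|\,dV+\int f\,d\|\delta V\|\Big),$$
*where $\Gamma$ depends only on $m$.*
3. *If $V\in\mathbf{IV}_m(\mathbf R^n)$ has finite mass and $\|\delta V\|\le\lambda\|V\|$ with $\lambda<\infty$, then $\operatorname{spt}\|V\|$ is compact and the density is at least one on it. Near each point of density one, $V$ is a hypersurface of class $C^{1,\alpha}$ with multiplicity one.*

**2.2 Theorem** (Menne [Men13, Theorem 1]). *Suppose $V\in\mathbf{IV}_m(U)$ and $\|\delta V\|$ is a Radon measure. Then countably many hypersurfaces of class $2$ cover $\|V\|$ almost all of $U$. Every hypersurface $M$ of class $2$ satisfies $\mathbf h(V;z)=\mathbf h(M;z)$ for $\|V\|$ almost all $z\in M$.*

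**2.3 Lemma** (Allard's strong constancy lemma [All86, §1]). *Suppose $\mu_k$ are Radon measures of bounded mass on an open ball $D\subset\mathbf R^m$, they converge weakly to $\theta\mathscr L^m$ for a number $\theta$, and*
$$\sup\Big\{\int\operatorname{div}X\,d\mu_k: X\in C_c^1(D,\mathbf R^m),\ \|X\|_{C^1}\le1\Big\}\to0 .$$
*Then $\mu_k\to\theta\mathscr L^m$ in total variation on compact subsets of $D$.*

**2.4 Theorem** (Santilli [San20]). *Suppose $V\in\mathbf{IV}_m(\mathbf R^n)$, $\|\delta V\|\le\lambda\|V\|$ with $\lambda<\infty$, $A=\operatorname{spt}\|V\|$, $Z\subset A$ and $\mathsc{}{\mathscr H}^m(Z)=0$. Then the pairs $(z,u)\in Z\times\mathbf S^m$ with $\operatorname{dist}(z+su,A)=s$ for some $s>0$ form an $\mathscr H^m$ null set. In particular, the points having a nearest point of $A$ in $Z$ form an $\mathscr L^n$ null set.*

**2.5 Theorem** (Delgadino and Maggi [DM19, Theorem 1]). *Suppose $E\subset\mathbf R^n$ has finite perimeter and positive, finite volume, $\lambda\in\mathbf R$, and $\delta V_E(X)=\lambda\int_{\partial^*E}X\cdot\nu_E\,d\mathscr H^m$ for all $X\in C^1_c(\mathbf R^n,\mathbf R^n)$. Then $E$ is almost equal to a finite union of disjoint open balls of radius $m/\lambda$.*

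## 3 A bound for the first variation

For $p\le n/2$ no upper density bound is available from which a trace inequality could be obtained. In this section the remainder term of the monotonicity identity is used instead, averaged over the centre.

**3.1 Lemma.** *Suppose $p=2n/(n+2)$, $K$ is a compact subset of $U$, $E$ is admissible in $U$, $w\in W^{1,p}(U)$ is continuous, and $H=w$ on $\Sigma$.*

*Then*
$$\int_{K\cap\Sigma}|H|\,d\mathscr H^m\le\Gamma\,\|w\|_{W^{1,p}}\big(\mathscr H^m(\Sigma)+\|w\|_{W^{1,p}}\big),$$
*where $\Gamma$ depends only on $n$, $K$ and $U$.*

*Proof.* Choose $\zeta_1,\zeta_2\in C_c^\infty(U)$ with values in $[0,1]$ and a compact neighbourhood $L$ of $\operatorname{spt}\zeta_1$ such that $\zeta_1=1$ on $K$ and $\zeta_2=1$ near $L$. For $a\in L$ define

$$
\Lambda(a)=\int_{K\cap\Sigma}\frac{((z-a)\cdot\nu_E(z))^2}{|z-a|^{m+2}}\,d\mathscr H^mz .
$$

The field $Y(z)=(\varepsilon^2+|z-a|^2)^{-m/2}(z-a)$ satisfies

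$$
\operatorname{div}_SY=m\,\frac{\varepsilon^2+|S^\perp(z-a)|^2}{(\varepsilon^2+|z-a|^2)^{m/2+1}},\qquad |Y|\le|z-a|^{2-n},\qquad|\operatorname{div}Y|\le\Gamma|z-a|^{1-n}.
$$

Since $\delta V_E(\zeta_2Y)=\int_E\operatorname{div}(\zeta_2wY)\,d\mathscr L^n$, letting $\varepsilon\to0+$ yields

$$
\Lambda\le\Gamma\big(\mathscr H^m(\Sigma)+I_2|\nabla(\zeta_2w)|+I_1|\zeta_2w|\big)\quad\text{on }L,
$$

where $I_s$ is the Riesz potential of order $s$. The exponent dual to $p$ is $p'=2n/(n-2)$. The operator $I_2$ maps $L^p$ to $L^{p'}$, the operator $I_1$ maps $L^2$ to $L^{p'}$, and $\|\zeta_2w\|_{L^2}\le\Gamma\|w\|_{W^{1,p}}$. Hence

$$
\|\Lambda\|_{L^{p'}(L)}\le\Gamma\big(\mathscr H^m(\Sigma)+\|w\|_{W^{1,p}}\big).
$$

Next, suppose $f\in C^1_c(\mathbf R^n)$ with $\operatorname{spt}f\subset L$, and $\nu$ is a unit vector. Multiplying $|f(z)|\le\int_0^\infty|\nabla f(z+su)|\,ds$ by $(u\cdot\nu)^2$ and integrating over $u\in\mathbf S^m$, one obtains

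$$
|f(z)|\le\Gamma\int|\nabla f(a)|\,\frac{((z-a)\cdot\nu)^2}{|z-a|^{m+2}}\,d\mathscr L^na .
$$

Take $\nu=\nu_E(z)$ and integrate over $K\cap\Sigma$. This gives

$$
\int_{K\cap\Sigma}|f|\,d\mathscr H^m\le\Gamma\|\nabla f\|_{L^p}\|\Lambda\|_{L^{p'}(L)}.
$$

The conclusion follows by applying this to mollifications of $\zeta_1w$. ∎

**3.2 Remark.** The exponent cannot be lowered. Suppose $1\le p<2n/(n+2)$, $R$ is small and $\varrho=R^{n/p-1}$. Let $E$ consist of about $(R/\varrho)^n$ separated balls of radius $\varrho$ in $\mathbf U(0,R)$. Let $w$ equal $m/\varrho$ times a cut-off function at scale $R$ which is one on $\mathbf U(0,R)$. As $R\to0+$, both $\|w\|_{W^{1,p}}$ and $P(E)$ remain bounded, whereas $\int_\Sigma|H|\,d\mathscr H^m$ is comparable to $R^{n+2-2n/p}$, which tends to infinity.

## 4 A decay estimate for the tilt

This section adapts the scheme of [Men12, 4.10, 9.4] to the tilt in $L^1$. The height is estimated in a higher Lebesgue space, a coercive estimate returns to the tilt, and the resulting inequality is iterated.

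**4.1 Lemma.** *Suppose $V\in\mathbf{IV}_m(U)$, $\|\delta V\|$ is a Radon measure, and $d:U\to\mathbf R$ is of class $2$.*

*Then $\|V\|$ almost every $a$ with $d(a)=0$ satisfies*
$$\lim_{r\to0+}r^{-m-1}\int_{\mathbf B(a,r)\times\mathbf G(n,m)}\big(r^{-1}|d(z)|+|S\nabla d(z)|\big)\,dV(z,S)=0 .$$

*Proof.* The measure $\sigma=(\|V\|+\|\delta V\|)\llcorner\{d\ne0\}$ is singular to $\|V\|\llcorner\{d=0\}$, and the density of $\|V\|$ is finite almost everywhere. Therefore $\|V\|$ almost every $a$ with $d(a)=0$ satisfies

$$
\eta(r):=r^{-m}\sigma(\mathbf B(a,r))\to0\quad\text{as }r\to0+ .
$$

Fix such $a$. Denote the quantity under the limit by $\phi(r)$, and let $q=m/(m-1)$. By rectifiability, $S\nabla d(z)=0$ for $V$ almost all $(z,S)$ with $d(z)=0$. In particular, $\eta(r)=0$ implies $\phi(r)=0$.

Consider small $r$ with $0<\eta(r)\le1$, and abbreviate $\eta=\eta(r)$ and $\psi=\phi(r)+\eta(r)$. The numbers $\Gamma$ may depend on the $C^2$ norm of $d$ near $a$. Choose $\zeta\in C^1_c(\mathbf U(a,r))$ with $0\le\zeta\le1$, $\zeta=1$ on $\mathbf B(a,r/2)$ and $|\nabla\zeta|\le4/r$.

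First, *the height is estimated*. Apply 2.1 (2) to $\zeta\big((d^2+\varepsilon^2)^{1/2}-\varepsilon\big)$ and let $\varepsilon\to0+$. Since $|d|\le\Gamma r$ on $\mathbf B(a,r)$, one obtains

$$
\int_{\mathbf B(a,r/2)}|d|^q\,d\|V\|\le\Gamma(r^{m+1}\psi)^q=\Gamma r^m(r^2\psi)^q. \tag{2}
$$

As $\|V\|(\mathbf B(a,r)\cap\{d\ne0\})\le\eta r^m$, Hölder's inequality implies

$$
\int_{\mathbf B(a,r/2)}|d|\,d\|V\|\le\Gamma\eta^{1/m}r^{m+2}\psi. \tag{3}
$$

Second, *a coercive estimate is derived*. For $t>0$ let $\beta(s)=t^{-1}\int_0^s(1+|u|/t)^{-q}\,du$. Then $\beta(0)=0$ and $|\beta|\le m-1$. The field $X=\zeta\,\beta(d)\nabla d$ satisfies

$$
\operatorname{div}_SX=\zeta\beta'(d)|S\nabla d|^2+\beta(d)\,\nabla\zeta\cdot S\nabla d+\zeta\beta(d)\operatorname{div}_S\nabla d .
$$

Both $X$ and the last summand vanish where $d=0$. Hence

$$
\int\zeta\beta'(d)|S\nabla d|^2\,dV\le\Gamma r^m\psi .
$$

By Hölder's inequality and (2),

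$$
\begin{aligned}
\Big(\int_{\mathbf B(a,r/2)\times\mathbf G(n,m)}|S\nabla d|\,dV\Big)^2
&\le\Gamma r^m\psi\int_{\mathbf B(a,r/2)\cap\{d\ne0\}}t\,(1+|d|/t)^q\,d\|V\|\\
&\le\Gamma r^{2m}\psi\big(t\eta+t^{1-q}(r^2\psi)^q\big).
\end{aligned}
$$

For $t=\eta^{-1/q}r^2\psi$ the right hand side equals $2\Gamma\eta^{1/m}r^{2m+2}\psi^2$. Together with (3) this yields the *iteration inequality*

$$
\phi(r/2)\le\Gamma\,\eta(r)^{1/(2m)}\big(\phi(r)+\eta(r)\big).
$$

Thus $\phi(r/2)\le(\phi(r)+\eta(r))/2$ for all small $r$. By induction $\phi$ is bounded near zero, and taking the upper limit gives the conclusion. ∎

**4.2 Remark.** For square summable mean curvature, a quadratic counterpart is due to Schätzle [Sch09, Theorem 3.1]. Related estimates occur in [Men13] and in Santilli [San26, §4]. The lemma is a variant of these, included in the form needed in Section 6.

## 5 An inequality for the uppermost sheet

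The part of $\Sigma$ visible from above is shown to be a weak subsolution, up to an error caused by the lid of the cylinder. The regularisation used is the sup-convolution from the theory of viscosity solutions.

**5.1 Lemma.** *Suppose $E$ is admissible in $U$, $D$ is an open ball in $\mathbf R^m$, $t>0$, $\overline D\times[-t,t]\subset U$,*
$$Y_\pm=\{x\in\overline D:(x,\pm t)\in\Sigma\},\qquad O=\{x\in D:(x,t)\notin\overline E\},$$
*and $\mathscr L^m(Y_-)=0$. Let $G$ be the set of $x\in O$ such that $\{x\}\times(-t,t)$ meets $\Sigma$, and let $\xi(x)$ be the highest point of this intersection.*

*Then $\xi(x)\notin Z$ and $\nu_E(\xi(x))_n\ge0$ for almost all $x\in G$, and*
$$\int_G\big(\nu_E(\xi)'\cdot\nabla\zeta+\zeta\,H(\xi)\big)\,d\mathscr L^m\ge-\Gamma\,\mathscr H^{m-1}(Y_+)$$
*whenever $\zeta\in C^1_c(D)$ and $0\le\zeta\le1$, where $\Gamma$ depends only on $m$.*

*Proof.* The projection of $Z$ is $\mathscr L^m$ null, and the segment from $\xi(x)$ to $(x,t)$ meets $\overline E$ only in $\xi(x)$. This proves the first assertion.

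Next it will be shown that *the integral is nonnegative if $\zeta\ge0$ is Lipschitzian with compact support in $O$*. Let

$$
A=\big(\Sigma\cap(\overline D\times[-t,t])\big)\cup\big(\overline D\times\{-t\}\big),\qquad
g_\varepsilon(x)=\max_{(y,s)\in A}\Big(s-\frac{|x-y|^2}{2\varepsilon}\Big),
$$

and $b(v)=(1+|v|^2)^{-1/2}v$ for $v\in\mathbf R^m$. The function $g_\varepsilon$ is semiconvex, and $g_\varepsilon\ge-t$ on $D$.

Suppose $g_\varepsilon$ is twice differentiable at $x\in\operatorname{spt}\zeta$. The maximiser $\xi_\varepsilon(x)=(y,s)$ is then unique, and $|x-y|^2\le4\varepsilon t$. For small $\varepsilon$, independently of $x$, it follows that $y\in O$ and $s<t$.

If $s=-t$, then $g_\varepsilon$ has a local minimum at $x$. Hence $\nabla g_\varepsilon(x)=0$ and $D^2g_\varepsilon(x)\ge0$.

If $s>-t$, then $(y,s)\in\Sigma$ and a paraboloid touches $A$ from above at this point. Therefore $(y,s)\notin Z$, and the segment $\{y\}\times(s,t]$ misses $\overline E$. Thus $E$ is, near $(y,s)$, the subgraph of a function $f$ of class $2$. For small $v$ one has

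$$
g_\varepsilon(x+v)\ge f(y+v)-\frac{|x-y|^2}{2\varepsilon},
$$

with equality at $v=0$. Since $Db$ is positive definite, one infers

$$
b(\nabla g_\varepsilon(x))=-\nu_E(y,s)',\qquad
\operatorname{tr}\big(Db(\nabla g_\varepsilon(x))\,D^2g_\varepsilon(x)\big)\ge-H(y,s).
$$

The Hessians of the mollifications of $g_\varepsilon$ are bounded below by $-1/\varepsilon$ and converge almost everywhere to $D^2g_\varepsilon$. Partial integration and Fatou's lemma therefore give

$$
-\int b(\nabla g_\varepsilon)\cdot\nabla\zeta\,d\mathscr L^m\ge\int\zeta\operatorname{tr}\big(Db(\nabla g_\varepsilon)\,D^2g_\varepsilon\big)\,d\mathscr L^m .
$$

Consequently,

$$
\int_{\{(\xi_\varepsilon)_n>-t\}}\big(\nu_E(\xi_\varepsilon)'\cdot\nabla\zeta+\zeta H(\xi_\varepsilon)\big)\,d\mathscr L^m\ge0 .
$$

Let $\varepsilon$ tend to zero along a sequence. Then $\xi_\varepsilon(x)$ tends to the highest point of $A$ over $x$. For $x\in G$ this point is $\xi(x)$. For $x\in O\setminus(G\cup Y_-)$ one eventually has $\xi_\varepsilon(x)_n=-t$. As $H$ is continuous on $\Sigma$ and $\nu_E$ is continuous on $\Sigma\setminus Z$, dominated convergence proves the assertion.

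Finally, let $\zeta$ be as in the lemma and assume $\mathscr H^{m-1}(Y_+)<\infty$. Given $\delta>0$, cover the compact set $Y_+$ by finitely many open balls with radii $\varrho_i\le\delta$ such that

$$
\sum_i\varrho_i^{m-1}\le\Gamma\mathscr H^{m-1}(Y_+)+\delta .
$$

Choose $\chi_i:\mathbf R^m\to[0,1]$ with Lipschitz constant $1/\varrho_i$ which vanishes on the $i$-th ball and equals one outside the doubled ball. Let $\chi=\chi_O\min_i\chi_i$. Since $D\cap\partial O\subset Y_+$, the preceding assertion applies to $\chi\zeta$. Moreover,

$$
\int_D|\nabla\chi|\,d\mathscr L^m\le\Gamma\sum_i\varrho_i^{m-1},\qquad
\mathscr L^m(O\cap\{\chi\ne1\})\le\Gamma\delta\sum_i\varrho_i^{m-1}.
$$

Using $|\nu_E'|\le1$ and letting $\delta\to0+$, one obtains the conclusion. ∎

## 6 The compactness theorem

Here 4.1, applied to the limit, is used to control the errors in 5.1, applied to the approximating sets.

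**6.1 Theorem.** *Suppose (H) holds.*

*Then the following three statements hold.*

1. *$V$ is integral, $\|V\|\ge\mathscr H^m\llcorner\partial^*E$, the function $w$ is locally summable on $\partial^*E$, and*
$$\delta V(X)=\int_{\partial^*E}w\,X\cdot\nu_E\,d\mathscr H^m\quad\text{for }X\in C^1_c(U,\mathbf R^n).$$
2. *$\partial^*E$ has mean curvature $w$. At $\mathscr H^m$ almost all $z\in\partial^*E$ there holds $\mathbf h(V;z)=-w(z)\nu_E(z)$, and $\Theta^m(\|V\|,z)=1$ unless $w(z)=0$.*
3. *$\|V\|$ almost everywhere, $w\ge0$ on $E^0$ and $w\le0$ on $E^1$.*

*Proof of (1).* By 2.1 (1), $V$ is integral and $\|\delta V\|$ is a Radon measure. Lower semicontinuity of the perimeter gives $\|V\|\ge\mathscr H^m\llcorner\partial^*E$. The functions $w_j$ and $\nabla w_j$ are locally equi-integrable, hence

$$
\delta V(X)=\lim_{j\to\infty}\int_{E_j}\operatorname{div}(w_jX)\,d\mathscr L^n=\int_E\operatorname{div}(wX)\,d\mathscr L^n .
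$$

In particular, $\chi_Ew$ has locally bounded variation.

Let $w^k=\max\{-k,\min\{k,w\}\}$. Mollification and dominated convergence show

$$
D(\chi_Ew^k)=\chi_E\nabla w^k\,\mathscr L^n-w^k\nu_E\,\mathscr H^m\llcorner\partial^*E .
$$

As $\chi_Ew^k$ is a truncation of $\chi_Ew$, one has $|D(\chi_Ew^k)|\le|D(\chi_Ew)|$. Therefore $w$ is locally summable on $\partial^*E$, and the formula follows as $k\to\infty$. ∎

*Proof of (2) and (3).* The main step is the following assertion.

*If $M\subset U$ is a hypersurface of class $2$, then $\|V\|$ almost every $a\in M$ has this property: whenever $e$ is a unit normal of $M$ at $a$ with*
$$|E\cap\mathbf B(a,r)\cap\{z:(z-a)\cdot e>0\}|=o(r^n),$$
*there holds $-\mathbf h(M;a)\cdot e\le w(a)$.*

**Choice of the point.** The assertion is local, so assume $M=\{d=0\}$ for some $d$ of class $2$ with nonvanishing gradient. Passing to a subsequence, assume $|\nabla w_j|\to\gamma$ weakly in $L^1_{\rm loc}$ and $\|\delta V_{E_j}\|\to\kappa$ weakly as Radon measures. At $\|V\|$ almost every $a\in M$ the following is true:

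- the conclusion of 4.1 and equation (1) hold;
- $\kappa(\mathbf B(a,r))=O(r^m)$;
- the dilations of $V$ about $a$ converge to the tangent plane of $M$ with some multiplicity $\theta\ge1$.

Fix such $a$, and $e$ as in the assertion. Assume $a=0$, $e=(0,\dots,0,1)$ and $\nabla d(0)\cdot e>0$. Near $0$, the hypersurface $M$ is the graph of a function $\varphi$ with $\varphi(0)=0$ and $\nabla\varphi(0)=0$. Moreover, $|d(z)|$ is comparable to $|z_n-\varphi(z')|$.

Let $r$ run through a sequence tending to zero, and put $B=\mathbf B(0,3r)$. Choose $j=j(r)$ so large that

$$
\int_{B\times\mathbf G(n,m)}\big(r^{-1}|d|+|S\nabla d|\big)\,dV_{E_j}=o(r^{m+1}), \tag{4}
$$

$$
\int_{B\cap\Sigma_j}|H_j-w_j|\,d\mathscr H^m+\int_B\big(r^{-1}|w_j-w(0)|+|\nabla w_j|\big)\,d\mathscr L^n=o(r^m), \tag{5}
$$

$$
|E_j\cap B\cap\{z_n>0\}|=o(r^n),\qquad\|\delta V_{E_j}\|(B)=O(r^m), \tag{6}
$$

and such that the dilations $W_r$ of $V_{E_j}$ by the factor $1/r$ converge to $T=\mathbf R^m\times\{0\}$ with multiplicity $\theta$.

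**Choice of the lid.** Let $D=\mathbf R^m\cap\mathbf U(0,r)$. By (4),

$$
\mathscr H^m\big(\Sigma_j\cap B\cap\{|z_n|\ge r/2\}\big)=o(r^{m+1}).
$$

Using Eilenberg's inequality, Fubini's theorem and (6), one finds $t\in(r/2,r)$ such that the sets associated to $E_j$, $D$ and $t$ in 5.1 satisfy

$$
\mathscr H^{m-1}(Y_+)=o(r^m),\qquad\mathscr L^m(D\setminus O)=o(r^m),\qquad\mathscr L^m(Y_-)=0. \tag{7}
$$

**Absence of holes.** Choose $\omega\in C^\infty_c(-1/2,1/2)$ with $\omega\ge0$ and $\omega(0)=1$. Let $\mu_r$ be the projection of $\omega(z_n)\|W_r\|$ to $\mathbf R^m\cap\mathbf U(0,2)$. Then $\mu_r\to\theta\mathscr L^m$ weakly. Testing $\delta W_r$ with the horizontal field $\omega(z_n)X(z')$ gives

$$
\Big|\int\operatorname{div}X\,d\mu_r\Big|\le\Gamma\|X\|_{C^1}\Big(\|\delta W_r\|(\mathbf B(0,3))+\int_{\mathbf B(0,3)\times\mathbf G(n,m)}|S-T|\,dW_r\Big).
$$

The expression in parentheses tends to zero. By 2.3, $\mu_r\to\theta\mathscr L^m$ in total variation on the unit ball. Hence the projection of $\Sigma_j\cap\{|z_n|<r/2\}$ covers $D$ up to a set of measure $o(r^m)$. In view of (7),

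$$
\mathscr L^m(D\setminus G)=o(r^m). \tag{8}
$$

**The two terms in 5.1.** Fix a nonzero $\zeta_0\in C^1_c(\mathbf R^m\cap\mathbf U(0,1))$ with $0\le\zeta_0\le1$, and let $\zeta(x)=\zeta_0(x/r)$. Let $N(x)$ be the upward unit normal of $M$ at $(x,\varphi(x))$. Then $|N'|\le\Gamma r$ on $D$, and $\operatorname{div}N'$ is continuous with value $-\mathbf h(M;0)\cdot e$ at $0$.

If $\nu$ is a unit vector with $\nu_n\ge0$, $S=\nu^\perp$, and $z$ is near $0$, then

$$
|\nu-N(z')|\le\Gamma\big(|S\nabla d(z)|+|d(z)|\big).
$$

Since $\xi$ is a section of an orthogonal projection, $\int_Gf(\xi)\,d\mathscr L^m\le\int_{B\cap\Sigma_j}f\,d\mathscr H^m$ for Borel functions $f\ge0$. Thus (4) implies

$$
\int_G|\nu_{E_j}(\xi)-N|\,d\mathscr L^m=o(r^{m+1}).
$$

Together with (8) this gives

$$
\int_G\nu_{E_j}(\xi)'\cdot\nabla\zeta\,d\mathscr L^m=\int_DN'\cdot\nabla\zeta\,d\mathscr L^m+o(r^m)=\mathbf h(M;0)\cdot e\int\zeta\,d\mathscr L^m+o(r^m).
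$$

For almost all $x\in D$ one has

$$
\sup_{|s|\le r}|w_j(x,s)-w(0)|\le\int_{-r}^r\big(r^{-1}|w_j(x,s)-w(0)|+|\nabla w_j(x,s)|\big)\,ds .
$$

Therefore (5) and (8) yield

$$
\int_G\zeta H_j(\xi)\,d\mathscr L^m=w(0)\int\zeta\,d\mathscr L^m+o(r^m).
$$

By 5.1 and (7), the sum of these two integrals is at least $-o(r^m)$. Dividing by $r^m$ proves the assertion.

**Conclusion.** The assertion also applies to the complements of the $\overline{E_j}$, with $w$ replaced by $-w$.

At $\mathscr H^m$ almost every $a\in M\cap\partial^*E$, the vector $\nu_E(a)$ is normal to $M$. Apply the assertion to $E$ with $e=\nu_E(a)$ and to its complement with $e=-\nu_E(a)$. One obtains $\mathbf h(M;a)=-w(a)\nu_E(a)$. By 2.2, $\partial^*E$ has mean curvature $w$ and $\mathbf h(V;\cdot)=-w\nu_E$ almost everywhere on it. On the other hand, part (1) gives $\Theta^m(\|V\|,\cdot)\,\mathbf h(V;\cdot)=-w\nu_E$ there. This proves (2).

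Outside $\partial^*E$, part (1) and 2.2 show that $\mathbf h(M;a)=\mathbf h(V;a)=0$ for $\|V\|$ almost all $a\in M$. The assertion then gives $0\le w(a)$ if $a\in E^0$, and $0\le-w(a)$ if $a\in E^1$. This proves (3). ∎

**6.2 Corollary.** *Suppose $p\ge2n/(n+2)$, $E_j$ are admissible in $U$, $w_j$ are continuous, $H_j=w_j$ on $\Sigma_j$, $\chi_{E_j}\to\chi_E$ in $L^1_{\rm loc}$, $V_{E_j}\to V$, and $w_j\to w$ weakly in $W^{1,p}_{\rm loc}$.*

*Then the conclusions of 6.1 hold.*

*Proof.* Lemma 3.1, applied in relatively compact open subsets of $U$, provides the last condition in (H). ∎

## 7 Almost constant mean curvature

First the possible limits are identified by the argument of Montiel and Ros [MR91], which becomes applicable through 6.1. Then the parts escaping to infinity are accounted for.

**7.1 Lemma.** *Suppose (H) holds with $U=\mathbf R^n$, the function $w$ equals a constant $\lambda$, and both $|E|$ and $\|V\|(\mathbf R^n)$ are finite.*

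*Then either $V=0$ and $|E|=0$, or $\lambda>0$, $V=V_E$, and $E$ is almost equal to a nonempty, finite union of disjoint open balls of radius $m/\lambda$.*

*Proof.* If $V=0$, then $P(E)=0$ and hence $|E|=0$. Suppose $V\ne0$.

By 6.1 (1) and 2.1 (3), $A=\operatorname{spt}\|V\|$ is compact and $\mathscr H^m\llcorner A\le\|V\|$. One may therefore assume that $E$ is a union of bounded components of $\mathbf R^n\setminus A$. Testing 6.1 (1) with a field equal to the identity near $A\cup E$ gives

$$
m\,\|V\|(\mathbf R^n)=n\lambda|E|. \tag{9}
$$

In particular, $\lambda>0$. Now 6.1 shows that $\mathscr H^m(A\cap E^1)=0$ and that $V$ has density one almost everywhere on $\partial^*E$.

Let $R$ be the set of points of $\partial^*E$ near which $A$ is a smooth hypersurface of mean curvature $\lambda$ with $E$ on one side. By 2.1 (3) and elliptic regularity, $R$ contains almost all of $\partial^*E$. Hence $A\setminus(R\cup E^0)$ is $\mathscr H^m$ null.

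A point of $A$ nearest to a point of $E$ lies on the boundary of a ball contained in $E$, so it does not belong to $E^0$. By 2.4, almost every point of $E$ thus has the form $z-s\nu_E(z)$ with $z\in R$, $s>0$ and $s\kappa_i(z)\le1$ for all principal curvatures $\kappa_i(z)$. Since $\sum_i\kappa_i=\lambda$, the area formula and the inequality of arithmetic and geometric means yield

$$
|E|\le\int_R\int_0^{1/\max_i\kappa_i}\prod_{i=1}^m(1-s\kappa_i)\,ds\,d\mathscr H^m
\le P(E)\int_0^{m/\lambda}\Big(1-\frac{s\lambda}m\Big)^mds=\frac{m\,P(E)}{n\lambda}.
$$

Comparison with (9) gives $\|V\|(\mathbf R^n)\le P(E)$. Therefore $V=V_E$, and 2.5 applies. ∎

**7.2 Theorem.** *Suppose $E_j$ are admissible in $\mathbf R^n$, $\lambda_j\in\mathbf R$, $0<v<\infty$, and*
$$|E_j|\to v,\qquad\sup_jP(E_j)<\infty,\qquad\int_{\Sigma_j}|H_j-\lambda_j|\,d\mathscr H^m\to0 .$$

*Then there are a subsequence, a positive integer $k$, a radius $\varrho$, and unions $F_j$ of $k$ disjoint open balls of radius $\varrho$ such that*
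$$|E_j\mathbin\triangle F_j|\to0,\qquad P(E_j)-P(F_j)\to0,\qquad\lambda_j\to m/\varrho .$$

*Proof.* Write $V_j=V_{E_j}$. For every closed unit cube $Q$, with doubled cube $2Q$, the Sobolev inequality for functions of bounded variation and 2.1 (2) give

$$
\begin{aligned}
|E_j\cap Q|&\le\Gamma\,|E_j\cap Q|^{1/n}\big(\|V_j\|(Q)+|E_j\cap Q|\big),\\
\|V_j\|(Q)&\le\Gamma\,\|V_j\|(Q)^{1/m}\big(\|V_j\|+\|\delta V_j\|\big)(2Q).
\end{aligned}\tag{10}
$$

Summing the first inequality over the cubes of the integer lattice shows that $\sup_Q|E_j\cap Q|$ stays away from zero. Hence a subsequence of suitable translates of $E_j$ converges locally to a set $E$ with $0<|E|<\infty$. Choose $X\in C^1_c(\mathbf R^n,\mathbf R^n)$ with $\int_E\operatorname{div}X\,d\mathscr L^n\ne0$. For these translates,

$$
\lambda_j\int_{E_j}\operatorname{div}X\,d\mathscr L^n=\delta V_j(X)+o(1).
$$

Thus $\lambda_j$ is bounded, and so is $\|\delta V_j\|(\mathbf R^n)$. Assume $\lambda_j\to\lambda$.

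Every sequence of translates now has a subsequence satisfying (H) with $w_j=\lambda_j$, and 7.1 applies to its limit. In particular, $\lambda>0$. Let $\varrho=m/\lambda$.

Passing to subsequences, select successively sequences of points $a_j^1,a_j^2,\dots$ whose mutual distances tend to infinity and for which the translates by $-a_j^i$ have a nonzero limit. By 7.1, this limit is a union $F^i$ of balls of radius $\varrho$, and the varifolds converge to $V_{F^i}$. Each step accounts for at least the area of one sphere of radius $\varrho$. Hence the selection cannot be continued beyond some number $l$ of steps.

Choose $s$ such that $\overline{F^i}\subset\mathbf U(0,s)$ for $i\le l$. Let $\mathcal Q_j$ consist of the lattice cubes which meet none of the balls $\mathbf U(a_j^i,s)$. Then

$$
\sup_{Q\in\mathcal Q_j}\big(|E_j\cap Q|+\|V_j\|(Q)\big)\to0 .
$$

Indeed, offending cubes at bounded distance from some $a_j^i$ would contradict the convergence to $F^i$, and any others would allow the selection to be continued.

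Summing (10) over $\mathcal Q_j$ shows that the total volume and area in these cubes tend to zero. Therefore $F_j=\bigcup_{i\le l}(a_j^i+F^i)$ has the asserted properties for large $j$. ∎

**7.3 Remark.** The exponent one is optimal. Take a lens bounded by two caps of unit spheres and round its edge at scale $\varepsilon$. Then $\int_\Sigma|H-m|^q\,d\mathscr H^m=O(\varepsilon^{1-q})$, which tends to zero for $0<q<1$. Also, convergence in Hausdorff distance cannot be asserted, since a tiny ball may be added anywhere outside $\overline{E_j}$.

## 8 Two geometric flows

In both applications the preceding theorems are applied to time slices of a time discrete scheme.

**8.1.** Suppose $E_0\subset\mathbf R^n$ is a bounded set of finite perimeter and $v=|E_0|>0$. For $h>0$ let $E_0^h=E_0$, and let $E_i^h$ minimise

$$
P(F)+h^{-1}\int_F\operatorname{sd}_{E^h_{i-1}}\,d\mathscr L^n+h^{-1/2}\big||F|-v\big| ,
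$$

where $\operatorname{sd}$ is the signed distance, negative inside. Put $E^h(t)=E^h_{\lfloor t/h\rfloor}$. A *flat volume preserving mean curvature flow* is a family $E(t)$ such that $|E^h(t)\mathbin\triangle E(t)|\to0$ for all $t$ along some sequence $h\to0+$.

The following is proven in all dimensions by Mugnai, Seis and Spadaro [MSS16, §3]; see also [JN23, §4]. Flat flows exist. The sets $E_i^h$ with $i\ge1$ are bounded $(\Lambda,r_0)$ perimeter minimisers, with constants depending on $h$. Their mean curvature equals a constant minus $\operatorname{sd}_{E^h_{i-1}}/h$, so they are admissible by 1.2. Denote the mean curvature and the constant belonging to $E^h(t)$ by $H^h(t)$ and $\lambda^h(t)$. Then, for small $h$ and $s,t\ge1$,

$$
\begin{gathered}
P(E^h(t))+h^{-1/2}\big||E^h(t)|-v\big|\le P(E_0),\qquad |E^h(s)\mathbin\triangle E^h(t)|\le\Gamma\,(h+|s-t|)^{1/2},\\
\int_1^\infty f^h(t)\,dt\le\Gamma\quad\text{for}\quad f^h(t)=\int_{\partial E^h(t)}|H^h(t)-\lambda^h(t)|^2\,d\mathscr H^m,
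\end{gathered}
$$

with $\Gamma$ independent of $h$.

**8.2 Theorem.** *Suppose $E(t)$ is a flat flow as in 8.1, and $\mathcal B_k$ is the class of unions of $k$ disjoint open balls of volume $v/k$ each.*

*Then there is a positive integer $k$ such that*
$$\lim_{t\to\infty}\inf\{|E(t)\mathbin\triangle F|:F\in\mathcal B_k\}=0 .$$

*Proof.* Passing to a subsequence of the time steps, assume that the measures $f^h\mathscr L^1$ converge weakly on $[1,\infty)$ to a finite measure $\sigma$. Suppose $t_j\to\infty$, and let

$$
\delta_j=\sigma([t_j,t_j+1])^{1/2}+1/j .
$$

Then $\delta_j\to0$. Choose a time step $h=h_j\le\delta_j$ with

$$
\int_{t_j}^{t_j+1}f^h\,dt\le\delta_j^2,\qquad|E^h(t_j)\mathbin\triangle E(t_j)|\le\delta_j .
$$

For large $j$ there exists $s_j\in[t_j,t_j+\delta_j]$ with $f^h(s_j)\le\delta_j$. By 8.1 and Hölder's inequality, the sets $E^{h_j}(s_j)$ satisfy the hypotheses of 7.2, and $|E^{h_j}(s_j)\mathbin\triangle E(t_j)|\to0$. Hence a subsequence of $E(t_j)$ approaches some $\mathcal B_k$, where $k\le k_0$ for a number $k_0$ determined by $n$, $v$ and $P(E_0)$. It follows that the distance from $E(t)$ to $\bigcup_{k\le k_0}\mathcal B_k$ tends to zero as $t\to\infty$.

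Distinct classes $\mathcal B_k$ have positive distance from each other. Otherwise, translating and passing to a local limit would produce a nonempty set which is a finite disjoint union of equal balls for two different radii. Since $E(t)$ depends continuously on $t\geq1$, the nearest class is eventually constant. ∎

**8.3 Theorem.** *Suppose $\mathbf T=\mathbf R^n/\mathbf Z^n$, and $E_0\subset\mathbf T$ has finite perimeter with $0<|E_0|<1$.*

*Then there are sets $E(t)$, continuous in measure for $t\ge0$ with $E(0)=E_0$, and a function $w\in L^2_{\rm loc}([0,\infty);W^{1,2}(\mathbf T))$ with the following two properties.*

1. *$\partial_t\chi_{E(t)}=\Delta w$ in the sense of distributions, and for $t\ge0$*
$$P(E(t))+\tfrac12\int_0^t\!\!\int_{\mathbf T}|\nabla w|^2\,d\mathscr L^n\,ds\le P(E_0).$$
2. *For almost all $t$, the reduced boundary $\partial^*E(t)$ has mean curvature $w(t)$, and there is an integral varifold satisfying 6.1 (1) and (2) with $E(t)$ and $w(t)$.*

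*Proof.* The scheme is that of [LS95], and the passage to the limit follows the pattern of [Rög05].

**The scheme.** For $h>0$ let $E^h_0=E_0$, and let $E_i^h$ minimise

$$
P(F)+(2h)^{-1}\|\chi_F-\chi_{E^h_{i-1}}\|_{\dot H^{-1}}^2\qquad\text{subject to }|F|=|E_0| .
$$

The second summand is Lipschitzian with respect to $|F\mathbin\triangle F'|$. Hence $E^h_i$ is a $(\Lambda,r_0)$ perimeter minimiser. By the Euler–Lagrange equation, its mean curvature is given by a solution $w_i^h$ of

$$
\Delta w^h_i=h^{-1}\big(\chi_{E^h_i}-\chi_{E^h_{i-1}}\big),
$$

which is of class $1$. So $E_i^h$ is admissible by 1.2. Comparison with $E^h_{i-1}$ gives

$$
P(E_i^h)+\frac h2\int|\nabla w_i^h|^2\,d\mathscr L^n\le P(E^h_{i-1}).
$$

The sets $F$ with $|F|=|E_0|$ and $P(F)\le P(E_0)$ form a class which is compact in measure and contains no trivial set. Each of them therefore admits a field $X$ with $\int_F\operatorname{div}X\,d\mathscr L^n\ge1$ and $\|X\|_{C^1}\le\Gamma$. Testing the Euler–Lagrange equation with $X$ and using Poincaré's inequality, one obtains

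$$
\|w_i^h\|_{W^{1,2}}\le\Gamma\big(1+\|\nabla w_i^h\|_{L^2}\big).
$$

Let $E^h(t)$ and $w^h(t)$ equal $E_i^h$ and $w_i^h$ for $(i-1)h<t\le ih$. Then

$$
\|\chi_{E^h(s)}-\chi_{E^h(t)}\|_{\dot H^{-1}}\le\Gamma(h+|s-t|)^{1/2}.
$$

In view of the perimeter bound, there is a sequence $h\to0+$ along which $E^h(t)\to E(t)$ in measure for all $t$, with a continuous limit, and $w^h\to w$ weakly in $L^2_{\rm loc}([0,\infty);W^{1,2})$. Property (1) follows.

**The curvature equation.** By Fatou's lemma, $w^h(t)$ has a weakly convergent subsequence in $W^{1,2}$ for almost every $t$. Fix such $t$. Since $2\ge2n/(n+2)$, Corollary 6.2 applies locally in $\mathbf T$ to every such subsequence, after a further extraction for the varifolds. Hence all weak cluster points of $w^h(t)$ belong to

$$
\mathcal A_t=\{u\in W^{1,2}(\mathbf T):\partial^*E(t)\text{ has mean curvature }u\}.
$$

This is a closed affine subspace, because norm convergence implies convergence $\mathscr H^m$ almost everywhere along a subsequence. Its members agree almost everywhere on $\partial^*E(t)$. Thus (2) follows once it is shown that $w(t)\in\mathcal A_t$ for almost all $t$.

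Fix $\tau<\infty$. For a positive integer $K$, let $\alpha^h$ be the characteristic function of $\{t:\|w^h(t)\|_{W^{1,2}}\le K\}$. Along a subsequence, $(\alpha^h,\alpha^hw^h)$ converges weakly in $L^2(0,\tau;\mathbf R\times W^{1,2})$ to some $(\alpha_K,w_K)$. Chebyshev's inequality gives

$$
\int_0^\tau\big(|1-\alpha_K|+\|w-w_K\|_{W^{1,2}}\big)\,dt\le\Gamma/K .
$$

By Mazur's lemma, certain convex combinations of the tails of this subsequence converge to $(\alpha_K(t),w_K(t))$ for almost all $t$. Moreover, $(\alpha_K(t),w_K(t))\to(1,w(t))$ for almost all $t$ along a sequence $K\to\infty$.

Fix $t$ for which all these convergences hold and $\mathcal A_t$ is as above. Let $\ell$ be a continuous linear functional with constant value $c$ on $\mathcal A_t$. Since all weak cluster points of $w^h(t)$ lie in $\mathcal A_t$,

$$
\alpha^h(t)\big(\ell(w^h(t))-c\big)\to0 .
$$

Therefore $\ell(w_K(t))=c\,\alpha_K(t)$ for every $K$, and hence $\ell(w(t))=c$. The Hahn–Banach theorem yields $w(t)\in\mathcal A_t$. ∎
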